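\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\USp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\mk}{\mathfrak{k}}
\newcommand{\mq}{\mathfrak{q}}
\newcommand{\msl}{\mathfrak{sl}}
\newcommand{\mso}{\mathfrak{so}}
\newcommand{\msu}{\mathfrak{su}}
\newcommand{\BQP}{\mathsf{BQP}}
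\newcommand{\ot}{\otimes}
\newcommand{\thm}[1]{Theorem~\ref{#1}}
\newcommand{\lem}[1]{Lemma~\ref{#1}}
\newcommand{\cor}[1]{Corollary~\ref{#1}}

\begin{document}
\title{Universality and encoded universality of quantum gate sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a set of qubit gates is universal on an encoded subspace
unless, after one change of basis applied to every qubit, its gates are all
non-entangling, all Clifford, or all monomial.  In particular, there is no
further family of qubit gates that generates only finite groups.  For qudits
of any dimension, we show that a gate set is universal on sufficiently many
qudits if and only if it preserves none of five explicit kinds of structure.
The gates may have any arity and may be infinite in number.  The proofs
combine adjoint irreducibility with an arithmetic test for indiscreteness,
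and they do not use the classification of finite simple groups.
\end{abstract}
\maketitle

\section{Introduction}

This article is about the closed groups generated by quantum gates.  A set
$\cG$ of gates, applied in all positions to $N$ qudits, generates a closed
subgroup $G_N$ of the unitary group.  We want to know when this group is
large enough for quantum computation.  Deutsch, Barenco, and Ekert \cite{DBE}
and Lloyd \cite{Lloyd} showed in 1995 that almost every gate on two or more
qubits is universal, which left the problem of listing the exceptions.

Some exceptions are harmless.  The exchange interaction has a symmetry, but
it is universal once each logical qubit is encoded in several physical
qubits \cite{KBLW}.  On the other hand, no encoding makes non-entangling
gates, Clifford gates, or monomial gates universal.  Whether there are other
such families is the central question in the classification problem for
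quantum gates, as posed for instance by Aaronson, Grier, and Schaeffer
\cite{AGS}.  We show that there are none.  (Definitions are in
Section~\ref{s:defs}.)

\begin{theorem} Let $\cG$ be any set of qubit gates.  Then exactly one of
the following holds.
\begin{enumerate}
\item[(a)] $\cG$ is encoded universal.
\item[(b)] There is an orthonormal basis of $\C^2$ in which the gates of
$\cG$ are all non-entangling, or all Clifford, or all monomial.
\end{enumerate}
In particular, (b) holds if every $G_N$ is finite modulo phases.
\label{th:qubit} \end{theorem}

For universality without encoding, we have a complete answer in every
dimension.  It is a quantum counterpart of the completeness criteria of Post
and Rosenberg \cite{Rosenberg} for classical gates.

\begin{theorem} Let $V = \C^d$ with $d \ge 2$, and let $\cG$ be any set of
gates on $V$.  Then $\cG$ fails to be universal if and only if at least one
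of the following holds.  In each case $n$ is the arity of the gate.
\begin{enumerate}
\item There is a unitary identification $V \cong (\C^q)^{\ot k}$, with $k
\ge 1$, for which every gate is non-entangling on $(\C^q)^{\ot kn}$.
\item There is a unitary identification $V \cong (\C^p)^{\ot k}$, with $p$
prime, for which every gate is Clifford on $(\C^p)^{\ot kn}$.
\item There is a $*$-subalgebra $\C1 \subsetneq B \subsetneq \End(V)$ such
that every gate normalizes $B^{\ot n}$.
\item There is a subspace $0 \subsetneq S \subsetneq V$ such that every gate
preserves $S^{\ot n}$.
\item There is an operator $X$ on $V$, either unitary and non-scalar or
antiunitary, such that every gate commutes with $X^{\ot n}$ up to a phase.
\end{enumerate}
If none of these holds, then $G_N = \U(V^{\ot N})$ for all large $N$.
\label{th:univ} \end{theorem}

We call $\cG$ \emph{primitive} if it satisfies none of conditions 1, 2, and
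3.  Both theorems come from the following description of the groups
generated by a primitive set.  Let $K_N$ be the commutator subgroup of the
identity component of $G_N$.

\begin{theorem} Let $\cG$ be a finite, primitive set of gates on $V = \C^d$.
For all large $N$, there is an orthogonal, $K_N$-invariant decomposition
$$V^{\ot N} = M_0 \oplus M_1 \oplus \cdots \oplus M_\ell,
    \qquad 1 \le \ell \le (N+1)^{d^2},$$
with these properties.
\begin{enumerate}
\item For $i \ge 1$, we have $\dim M_i \ge (d-\frac12)^N$, and $K_N$ acts on
$M_i$ as the full group $\SU(M_i)$, $\SO(M_i)$, or $\USp(M_i)$.
\item Every irreducible summand of $M_0$ has dimension less than
$(d-\frac12)^N$, and $\dim M_0 \le (N+1)^{d^2}(d-\frac12)^N$.
\end{enumerate}
\label{th:sectors} \end{theorem}

\begin{corollary} Let $\cG$ be a primitive set of gates on $\C^d$.
\begin{enumerate}
\item $\cG$ is encoded universal.
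\item Suppose that $\cG$ is finite, is closed under inverses, and has
algebraic matrix entries.  Then every language in $\BQP$ is decided with
bounded error by uniform, polynomial-size circuits over $\cG$ whose inputs
and final measurements are in the standard basis.
\end{enumerate}
\label{c:bqp} \end{corollary}

The earlier classifications that we know of restrict the gates.  Brylinski
and Brylinski \cite{BB} assume that all one-qudit gates are available, and
Nebe, Rains, and Sloane \cite{NRS} treat groups that contain the Clifford
group.  Classical reversible gates were classified in \cite{AGS}, Clifford
gates by Grier and Schaeffer \cite{GS}, and commuting two-qubit Hamiltonians
by Bouland, Man\v{c}inska, and Zhang \cite{BMZ}.  For unrestricted gates,
the closest result is due to Ivanyos \cite{Ivanyos}.  Following work of
Jeandel \cite{Jeandel}, he proved that universality is decidable, by showing
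that it can be tested on about $d^8n$ qudits.  Karamchedu, Fox, and Gottesman
\cite{KFG} lowered this to about $d^4n$.  Those results test a given gate
set, but they do not list the sets that fail the test or address encoding.
They also depend on the classification of finite simple groups through the
work of Guralnick and Tiep \cite{GT}.

Our plan is taken from Kuperberg's proof that the Jones braid
representations are dense \cite{Kuperberg}.  One shows that the adjoint
representation is irreducible, proves indiscreteness by a separate
arithmetic argument, and then compares the simple factors that act on
different sectors.  Kuperberg obtains adjoint irreducibility from the
branching rules of the Jones representations.  An arbitrary gate set has no
known branching rules, so we use Ivanyos's observation that the invariants
of $G_N$, for all $N$ at once, are governed by one polynomial ideal.  The
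main new step is to determine the non-degenerate zeros of such ideals
(Lemmas~\ref{l:pair} and~\ref{l:smooth}).  The tools are stated in
Section~\ref{s:tools} and proved in Section~\ref{s:toproofs}, and the
theorems follow in Section~\ref{s:main}.

In Section~\ref{s:other} we prove part 2 of \cor{c:bqp} and the following
consequence of \thm{th:univ}.

\begin{corollary} Let $\mathcal{H}$ be a set of traceless Hamiltonians, each
acting on some number $n$ of qubits.  The gates $\exp(isH)$, with $s \in \R$
and $H \in \mathcal{H}$, fail to be universal if and only if at least one
of the following holds.
\begin{enumerate}
\item[(a)] For some $\psi \ne 0$, every $H$ has $\psi^{\ot n}$ as an
eigenvector.
\item[(b)] For some non-scalar $X \in \U(2)$, every $H$ commutes with
$X^{\ot n}$.
\item[(c)] In some orthonormal basis of $\C^2$, every $H$ is antisymmetric.
\item[(d)] Every $H$ is a linear combination of Pauli strings of odd weight.
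\end{enumerate}
\label{c:ham} \end{corollary}

Childs, Leung, Man\v{c}inska, and Ozols \cite{CLMO} determined which
two-qubit Hamiltonians are universal on two qubits.  They found obstructions
of the above kinds on more qubits and left that case open.  \cor{c:ham}
settles it when the number of qubits is large.

\section{Definitions for the main results}
\label{s:defs}

\subsection{Gates}

Fix $V = \C^d$ with $d \ge 2$ and let $A = \End(V)$.  A \emph{gate} of
arity $n \ge 1$ is a unitary operator $U$ on $V^{\ot n}$.  Throughout, $n$
is the arity of the gate under discussion.  The tensor factors are
\emph{sites}, and $a^{(x)}$ means the operator $a \in A$ placed at site $x$.
A gate acts on $A^{\ot n}$ by conjugation.  Associative subalgebras contain
$1$.

Given a set of gates $\cG$, let $G_N$ be the closed subgroup of $\U(V^{\ot
N})$ generated by the phases and by the gates applied to all ordered tuples
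of distinct sites.  The set $\cG$ is \emph{universal} if $G_N = \U(V^{\ot
N})$ for some $N \ge 2$.  It is \emph{encoded universal} if there are an $N$
and a 2-dimensional subspace $L \subseteq V^{\ot N}$ such that every element
of $\SU(L \ot L)$ is the restriction of an element of $G_{2N}$.  Since
two-qubit gates generate all unitaries, $G_{kN}$ then realizes all of
$\SU(L^{\ot k})$ for every $k \ge 2$.

A unitary on $(\C^q)^{\ot m}$ is \emph{non-entangling} if it is a permutation
of the factors times a tensor product of unitaries on $\C^q$.  It is
\emph{monomial} if it permutes the standard basis up to phases.  For $p$
prime, the \emph{Pauli group} on $(\C^p)^{\ot m}$ is generated by the phases
and by the operators $e_j \mapsto e_{j+1}$ and $e_j \mapsto e^{2\pi
ij/p}e_j$ on each factor.  A unitary is \emph{Clifford} if it normalizes
this group.  The symbols $\SO(M)$ and $\USp(M)$ denote the compact groups,
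with $M$ as their defining complex representation.

We also need two auxiliary groups.  Let $\Gamma_N$ be the group generated
by the gates in all positions together with the permutations $S_N$ of the
sites, and let $\Delta_N$ be its commutator subgroup.

\subsection{Tensors}

The \emph{support} in $X$ of a tensor $R \in X \ot Y$ is the smallest
subspace $X'$ with $R \in X' \ot Y$.  The support of $R^{\ot n}$ in $X^{\ot
n}$ is then $(X')^{\ot n}$.  If $R$ is an eigenvector of $g \ot h$, with $g$
and $h$ invertible, then $g$ preserves $X'$.

Let $W = V_1 \ot \cdots \ot V_k$, where each $V_j$ is $V$ or $V^*$.  We call
these factors \emph{slots}, to distinguish them from sites.  A gate $U$ acts
on each $V_j^{\ot n}$, and so it acts by a unitary $U_W$ on
$$W^{\ot n} = V_1^{\ot n} \ot \cdots \ot V_k^{\ot n}.$$
In the same way, $\Gamma_N$ acts on $W^{\ot N}$.  A non-zero tensor $T \in W$
is \emph{stable} if $T^{\ot n}$ is an eigenvector of $U_W$ for every $U \in
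\cG$.  In this case $T^{\ot N}$ is a common eigenvector of $\Gamma_N$, so it
is fixed by $\Delta_N$.  The tensor $T$ is \emph{non-degenerate} if its
support in each slot $V_j$ is all of $V_j$.

For a function $\chi:\cG \to \C$, let $I_\chi \subseteq \C[W]$ be the
homogeneous ideal generated by the coordinates of the polynomial maps
$$T \mapsto (U_W - \chi(U))\,T^{\ot n}, \qquad U \in \cG.$$
Its non-zero zeros are the stable tensors with eigenvalues $\chi$.

\section{The tools}
\label{s:tools}

For a closed subgroup $K \subseteq \U(M)$, define the moments
$$m_t(K) = \int_K |\Tr g|^{2t}\,dg
    = \dim \bigl(M^{\ot t} \ot (M^*)^{\ot t}\bigr)^K.$$

\begin{lemma}[Adjoint] Let $K \subseteq \U(M)$ be closed, irreducible, and
infinite modulo phases, with $\dim M \ge 4$.  If $m_2(K) = 2$, then $K
\supseteq \SU(M)$.  If $M$ is self-dual and $m_2(K) = 3$, then the identity
component of $K$ is $\SO(M)$ or $\USp(M)$.
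\label{l:adj} \end{lemma}

This is the adjoint lemma of \cite{Kuperberg}, in the form known as Larsen's
alternative \cite{Katz}.  The next lemma supplies its hypothesis that $K$
is infinite.

\begin{lemma}[Indiscreteness] There is an absolute constant $t_0 \ge 2$ with
the following property.  If $m_t(K) = t!$ for all $t \le t_0$, or if $m_t(K)
= (2t-1)!!$ for all $t \le t_0$, then $K$ is infinite modulo phases.
\label{l:indisc} \end{lemma}

Much sharper statements follow from the classification of finite simple
groups \cite{GT}.  Our proof instead adapts Burnside's argument that a
non-linear irreducible character has a zero.

The next four lemmas rule out invariant structures for a primitive gate set.
They share one idea: a quantity that is multiplicative over the sites takes
its extreme non-trivial value only on objects that live at a single site.
Call a subspace $E \subseteq A$ a \emph{local space} if $E \not\subseteq \C1$
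and every gate preserves
$$\C1 + E^{(1)} + \cdots + E^{(n)} \subseteq A^{\ot n}.$$

\begin{lemma}[Locality] A primitive gate set has no local space.
\label{l:local} \end{lemma}

\begin{lemma}[Spectrum] Let $\cG$ be primitive.  Let $\Psi:A \to A$ be a
diagonalizable linear map whose eigenvalues lie in $[0,1]$ and whose fixed
space is $\C1$.  If $\Psi^{\ot n}$ commutes with the action of every gate,
then $\Psi$ has rank 1.
\label{l:spec} \end{lemma}

\begin{lemma}[Subalgebra] Let $\cG$ be primitive, and let $B \subseteq A$ be
a subalgebra, not necessarily closed under adjoints.  If every gate
normalizes $B^{\ot n}$, then $B = \C1$ or $B = A$.
\label{l:subalg} \end{lemma}

\begin{lemma}[Summands] Let $\cG$ be primitive, and let $E_0 = \C1, E_1,
\ldots, E_r$ be linearly independent non-zero subspaces of $A$.  If every
gate permutes the spaces $E_{i_1} \ot \cdots \ot E_{i_n}$, then $r = 0$.
\label{l:summands} \end{lemma}

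The Clifford group arises in the proof of \lem{l:summands}.  To produce
spaces to which that lemma applies, we use the centroid of a tensor.  Let
$R \in D_1 \ot \cdots \ot D_m$ have full support in each factor.  Its
\emph{centroid} $Z(R)$ is the set of $z \in \End(D_1)$ such that, for every
$j \ne 1$, there is a $z_j \in \End(D_j)$ with $zR = z_jR$.  Here each
operator acts on its own factor.

\begin{lemma}[Centroid] If $m \ge 3$, then $Z(R)$ is a commutative algebra.
If $R^{\ot n}$ is viewed as a tensor in $D_1^{\ot n} \ot \cdots \ot D_m^{\ot
n}$, then $Z(R^{\ot n}) = Z(R)^{\ot n}$.
\label{l:centroid} \end{lemma}

The centroid and its commutativity are well known; for $m=3$ it is the
111-algebra of \cite{JLP}.  We now come to the two main lemmas.

\begin{lemma}[Pairing] Let $\cG$ be primitive and let $T \in W$ be stable
and non-degenerate.  Then the slots can be matched in pairs so that $T = T_1
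\ot \cdots \ot T_s$, where $T_i$ is a stable, non-degenerate tensor in the
$i$th pair of slots.
\label{l:pair} \end{lemma}

\begin{example} Primitivity is needed.  The tensor $\sum_j e_j \ot e_j \ot
e_j^* \ot e_j^*$ is stable for all monomial gates.  The tensor $\sum_P P^{\ot
4} \in (V \ot V^*)^{\ot 4}$, summed over the identity and the three Pauli
matrices, is stable for all qubit Clifford gates.  (See \cite{GNW} for the
general theory of such tensors.)  Neither is a product of pairs.
\end{example}

\begin{lemma}[Smoothness] Let $\cG$ be primitive and let $T$ be a
non-degenerate zero of $I_\chi$.  Then the local ring of $\C[W]/I_\chi$ at
$T$ is regular.
\label{l:smooth} \end{lemma}

The next lemma converts these facts into information about $\Delta_N$.  The
first paragraph of its proof is the idea of Ivanyos \cite{Ivanyos}.

\begin{lemma}[Spanning] Let $\cG$ be finite and primitive, and fix $W$.  For
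all large $N$, the $\Delta_N$-fixed vectors in $W^{\ot N}$ are symmetric
tensors, and they are spanned by:
\begin{enumerate}
\item[(a)] the vectors $T^{\ot N}$ with $T$ stable and non-degenerate;
\item[(b)] fixed vectors whose support in some $V_j^{\ot N}$ has dimension
less than $(d-\frac12)^N$.
\end{enumerate}
If every stable tensor in $W$ is non-degenerate, then (b) can be omitted.
\label{l:span} \end{lemma}

Finally, we can always pass to finitely many gates.

\begin{lemma}[Compactness] A primitive gate set has a finite primitive
subset.  A gate set that satisfies none of the five conditions of
\thm{th:univ} has a finite subset that satisfies none of them.
\label{l:finite} \end{lemma}

\section{Proofs of the tools}
\label{s:toproofs}

Primitivity is unchanged by complex conjugation.  So Lemmas~\ref{l:local}
through~\ref{l:summands} apply to the action of the gates on $\End(V^*)$ as
well as on $\End(V)$, and we will use them in either kind of slot.

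\begin{proof}[Proof of \lem{l:adj}] The number $m_2(K)$ is the sum of the
squares of the multiplicities in the $K$-module $\End(M)$.  The complexified
Lie algebra $\mk$ of $K$ is a submodule of $\End(M)$ that is not contained
in $\C1$.  If $m_2(K) = 2$, then $\msl(M)$ is irreducible, so $\mk \supseteq
\msl(M)$.  If $M$ is self-dual, then $K$ preserves a symmetric or alternating
form, and $\mk$ lies in the Lie algebra $\mathfrak{h}$ of that form.  The
module $\End(M)$ is the sum of $\C1$, $\mathfrak{h}$, and a non-zero
complement.  If $m_2(K) = 3$, then all three are irreducible, so $\mk =
\mathfrak{h}$.
\end{proof}

\begin{proof}[Proof of \lem{l:indisc}] Suppose that $m_1(K) = 1$ and that
the image $\bar K$ of $K$ in $\PU(M)$ is finite.  The function $y(g) = |\Tr
g|^2$ is a character of $\bar K$, which we regard as a random variable with
mean 1.  Its values are algebraic integers.  Each Galois automorphism sends
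$y(g)$ to $y(g^j)$ for some $j$ prime to $|\bar K|$.  So the product of the
non-zero values $y(g)$, over $g \in \bar K$, is a positive integer.  With
$p = \Pr[y=0]$, this gives
$$\E\bigl[(y - 1 - \log y)\,1_{y>0}\bigr] \le 1 - (1-p) = p.$$
Let $f(y) = \min(1,y-1-\log y)$, with $f(0) = 1$.  Then $\E f(y) \le 2p$.
The function $f$ is bounded and continuous on $[0,\infty)$, and it is
positive except at $y=1$.

If there were no $t_0$, then along some sequence of such groups, every
moment of $y$ would converge to that of $|z|^2$, where $z$ is a standard
complex Gaussian or a standard real Gaussian.  Both laws are determined by
their moments, so $y$ would converge to $|z|^2$ in distribution.  Neither
law has atoms.  Hence $p \to 0$ while $\E f(y)$ has a positive limit, a
contradiction.
\end{proof}

\begin{proof}[Proof of \lem{l:local}] Let $E$ be a local space, and let $\mk
\subseteq \msl(V)$ be the Lie algebra generated by the traceless parts of
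the elements of $E$ and of their adjoints.  Then $\mk \ne 0$, and every gate
preserves $\mk^{(1)} \oplus \cdots \oplus \mk^{(n)}$.  This space generates
the associative algebra $B^{\ot n}$, where $B$ is the $*$-algebra generated
by $\mk$.  Since condition 3 fails, $B = A$.

Thus $\mk$ is irreducible and traceless, so it is the complexification of a
compact semisimple Lie algebra.  Its simple ideals $\mk_i$ generate
commuting matrix $*$-algebras $B_i$ with $A = \bigotimes_i B_i$.  Each gate
permutes the simple ideals $\mk_i^{(x)}$, so it permutes the algebras
$B_i^{(x)}$.  All $B_i$ have the same dimension, since otherwise those of
least dimension would generate an algebra as in condition 3.  A unitary that
permutes the matrix algebras of the factors of $(\C^q)^{\ot kn}$ is
non-entangling.  So condition 1 holds, contrary to primitivity.
\end{proof}

\begin{proof}[Proof of \lem{l:spec}] If not, let $\lambda$ be the largest
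eigenvalue of $\Psi$ in $(0,1)$, and let $E$ be its eigenspace.  The
$\lambda$-eigenspace of $\Psi^{\ot n}$ is $\sum_x E^{(x)}$.  So $E$ is a
local space, contrary to \lem{l:local}.
\end{proof}

\begin{proof}[Proof of \lem{l:subalg}] Suppose that $\C1 \ne B \ne A$, and
let $B^\dagger$ be the algebra of adjoints of elements of $B$.  The gates
normalize $(B \cap B^\dagger)^{\ot n}$, so $B \cap B^\dagger = \C1$ by
primitivity.  Let $P$ and $P'$ be the Hilbert--Schmidt orthogonal projections
of $A$ onto $B$ and $B^\dagger$.  By \lem{l:spec}, $PP'P$ has rank 1.  So
the traceless part $B_0 \ne 0$ of $B$ is orthogonal to $B^\dagger$.  In other
words, $\Tr(bb') = 0$ for all $b \in B_0$ and $b' \in B$.  Thus $B_0$ is an
ideal of $B$ in which all powers of all elements are traceless.  It is
therefore nilpotent, and the orthogonal complement $E$ of $B_0^2$ in $B_0$
is non-zero.

The traceless part $J$ of $B^{\ot n}$ is the orthogonal sum of the products
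that have $B_0$ at a non-empty set of sites and $\C1$ elsewhere.  Its square
$J^2$ is the sum of the spaces $(B_0^2)^{(x)}$ and of those products that
have $B_0$ at two or more sites.  The gates preserve $J$ and $J^2$, and the
orthogonal complement of $J^2$ in $J$ is $\sum_x E^{(x)}$.  This contradicts
\lem{l:local}.
\end{proof}

\begin{proof}[Proof of \lem{l:summands}] Suppose that $r \ge 1$, and let
$\delta$ be the least of the dimensions of $E_1, \ldots, E_r$.  If $\delta
\ge 2$, then a product space of dimension $\delta$ has exactly one factor
other than $E_0$.  So the sum of the $E_i$ of dimension $\delta$ is a local
space, which is impossible.

Thus $\delta = 1$.  Let $\cS \subseteq A$ be the closure of the set of all
products of elements of the 1-dimensional spaces $E_i$ and of their
adjoints.  It is a closed cone and a monoid, and it has a non-scalar element.
The set
$$\cS_n = \{s_1 \ot \cdots \ot s_n : s_x \in \cS\}$$
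is the closed $*$-monoid generated by the 1-dimensional product spaces, so
every gate preserves it.

Suppose that $s^\dagger s$ is non-scalar for some $s \in \cS$.  Its
normalized powers converge to an orthogonal projection in $\cS$ other than
$0$ and $1$.  Let $\kappa < d$ be the largest rank of such a projection in
$\cS$, and let $e$ be any one of rank $\kappa$.  Then $Ue^{(x)}U^{-1}$ is a
projection in $\cS_n$, so it is a tensor product of non-zero projections in
$\cS$.  Its rank is $\kappa d^{n-1}$, so one factor has rank $\kappa$ and
the others are $1$.  Hence the projections of rank $\kappa$ in $\cS$ span a
local space, which is impossible.

So all elements of $\cS$ are multiples of unitaries.  They define a
non-trivial closed subgroup $H \subseteq \PU(V)$, and every gate normalizes
$H^n \subseteq \PU(V^{\ot n})$.  The group $H$ is finite, because otherwise
its Lie algebra would span a local space.  If $H$ had trivial center, then
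every non-identity element of $H^n$ with the fewest conjugates would be
non-trivial at only one site.  The lifts of the corresponding elements of
$H$ would again span a local space.

Thus for some prime $p$, the group $H_0$ of central elements of $H$ of order
dividing $p$ is non-trivial.  Every gate normalizes $H_0^n$.  The lifts of
$H_0$ span a $*$-algebra, which is all of $A$ because condition 3 fails.
The scalar-valued commutator pairing on the $\mathbb{F}_p$-vector space $H_0$
is therefore non-degenerate, and $V$ is irreducible under the lifts.  By the
finite Stone--von Neumann theorem, there is a unitary identification $V
\cong (\C^p)^{\ot k}$ under which the lifts of $H_0$ form the Pauli group.
So condition 2 holds, contrary to primitivity.
\end{proof}

\begin{proof}[Proof of \lem{l:centroid}] Let $F_j$ be the support of $R$ in
$\bigotimes_{i \ne j} D_i$.  Since $R$ has full support in both factors of
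$F_j \ot D_j$, the operator $z_j$ exists if and only if $zF_j \subseteq
F_j$.  So $Z(R)$ is an algebra.  If $z,z' \in Z(R)$, then
$$zz'R = zz'_3R = z'_3z_2R = z_2z'_3R = z_2z'R = z'zR.$$
Thus $zz' = z'z$, because $R$ has full support in $D_1$.

For the second claim, it is enough to show that $Z(R \ot R') = Z(R) \ot
Z(R')$ for two tensors $R$ and $R'$.  The inclusion $\supseteq$ is clear.
Conversely, let $\sum_\alpha u_\alpha \ot u'_\alpha$ preserve each $F_j \ot
F'_j$ with $j \ne 1$, and take the $u'_\alpha$ to be linearly independent.
They remain independent as maps defined on $F'_j$, because $F'_j$ has full
support in $D'_1$.  Passing to the quotient by $F_j$ in the first factor, we
find that $u_\alpha F_j \subseteq F_j$ for each $\alpha$.  So the operator
lies in $Z(R) \ot \End(D'_1)$.  By symmetry it lies in $\End(D_1) \ot Z(R')$,
and hence in $Z(R) \ot Z(R')$.
\end{proof}

The first half of the next proof is a version of the tensorization of
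maximal correlation \cite{Beigi}.

\begin{proof}[Proof of \lem{l:pair}] Normalize $T$ and let $A_j =
\End(V_j)$.  For a set of slots $J$, let $\rho_J$ be the reduced density
matrix of $T$ on $J$.  Stability implies that $\rho_J^{\ot n}$ commutes with
the action of each gate.  Non-degeneracy says that each $\rho_j$ is
invertible, or equivalently that $a \mapsto aT$ is injective on $A_j$.  Call
$J$ \emph{dependent} if $\rho_J \ne \bigotimes_{j \in J} \rho_j$.  The set
of all slots is dependent, since its density matrix has rank 1.  Number the
slots so that $J = \{1,\ldots,m\}$ is a minimal dependent set; then $m \ge 2$.

Suppose first that $m = 2$.  For $j = 1,2$, let $P_j$ be the orthogonal
projection of $W$ onto $A_jT$.  For $a \in A_j^{\ot n}$, we have
\begin{equation}
U_W\,a\,T^{\ot n} = \chi(U)\,(UaU^{-1})\,T^{\ot n},
\label{e:equiv} \end{equation}
where $\chi(U)$ is the eigenvalue on $T^{\ot n}$.  So $U_W$ commutes with
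$P_j^{\ot n}$.  Identify $A_1$ with $A_1T$, and let $\Psi$ be the operator
on $A_1$ that corresponds to $P_1P_2P_1$.  It is diagonalizable with
eigenvalues in $[0,1]$, and $\Psi^{\ot n}$ commutes with the action of each
gate by \eqref{e:equiv}.  The fixed space of $\Psi$ is
$$B = \{a \in A_1 : aT \in A_2T\},$$
and that of $\Psi^{\ot n}$ is $B^{\ot n}$.  The space $B$ is a subalgebra,
because $aT = bT$ and $a'T = b'T$ with $b,b' \in A_2$ imply $aa'T = b'bT$.
By \lem{l:subalg}, $B$ is $\C1$ or $A_1$.

If $B = \C1$, then $\Psi$ has rank 1 by \lem{l:spec}.  So every vector of
$A_1T$ that is orthogonal to $T$ is orthogonal to $A_2T$.  This says that
$\rho_J = \rho_1 \ot \rho_2$, which is false.  Hence $B = A_1$, and
$$(A_1 \ot A_2)T = A_2T.$$
The left side has dimension $d^2 \operatorname{rank} \rho_J$ and the right
side has dimension $d^2$.  So $\rho_J$ has rank 1, and $T = T_1 \ot T'$ with
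$T_1 \in V_1 \ot V_2$.  Both factors are stable and non-degenerate, and the
lemma follows by induction on the number of slots.

It remains to exclude $m \ge 3$.  By minimality, the partial trace of
$\rho_J - \rho_1 \ot \cdots \ot \rho_m$ over any one slot is zero.  Thus
$$R := (\rho_1 \ot \cdots \ot \rho_m)^{-1}\rho_J = 1 \ot \cdots \ot 1 + R',
    \qquad 0 \ne R' \in \bigotimes_{j=1}^m \rho_j^{-1}\msl(V_j).$$
Since $1 \notin \rho_j^{-1}\msl(V_j)$, the support of $R$ in $A_j$ is $D_j =
\C1 \oplus D'_j$, where $D'_j \ne 0$ is the support of $R'$.  For every $j$,
the projection of $D_j$ onto $\C1$ along $D'_j$ sends $R$ to $1 \ot \cdots
\ot 1$.  So this projection for $j=1$ is a rank 1 idempotent in $Z(R)$.  The
primitive idempotents of the commutative algebra $Z(R)$ therefore give a
decomposition
$$D_1 = E_0 \oplus E_1 \oplus \cdots \oplus E_r,
    \qquad E_0 = \C1, \qquad r \ge 1.$$
By \lem{l:centroid}, and because the ground field is $\C$, the primitive
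idempotents of $Z(R^{\ot n})$ have the images $E_{i_1} \ot \cdots \ot
E_{i_n}$.  A gate acts on each $D_j^{\ot n}$ and fixes $R^{\ot n}$.  So it
normalizes $Z(R^{\ot n})$ and permutes these images.  This contradicts
\lem{l:summands}.
\end{proof}

\begin{proof}[Proof of \lem{l:smooth}] A vector $T' \in W$ lies in the
Zariski tangent space at $T$ if and only if every $U_W - \chi(U)$
annihilates
$$\partial(T') = \sum_{x=1}^n T^{\ot (x-1)} \ot T' \ot T^{\ot (n-x)}.$$
By \lem{l:pair}, write $W = W_1 \ot \cdots \ot W_s$ and $T = T_1 \ot \cdots
\ot T_s$, where each $W_i$ is a pair of slots.  Let $A_i$ be the endomorphism
algebra of the first slot of $W_i$.  Then $a \mapsto aT_i$ is a bijection
from $A_i$ to $W_i$.

Decompose a tangent vector as $T' = \sum_J T'_J$ over the subsets $J
\subseteq \{1,\ldots,s\}$, where
$$T'_J \in \bigotimes_{i \in J} T_i^\perp \ot \bigotimes_{i \notin J} \C T_i,
\qquad \text{so that} \qquad
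\partial(T'_J) \in \bigotimes_{i \in J} (T_i^{\ot n})^\perp
    \ot \bigotimes_{i \notin J} \C T_i^{\ot n}.$$
The spaces on the right are mutually orthogonal and $U_W$-invariant.  So each
$T'_J$ is a tangent vector.

We claim that $T'_J = 0$ when $|J| \ge 2$.  If not, choose $i \in J$ and
write $T'_J = \sum_\alpha a_\alpha T_i \ot f_\alpha$, with linearly
independent $a_\alpha \in A_i$ and linearly independent $f_\alpha$.  The
vectors $a_\alpha T_i$ are orthogonal to $T_i$.  Since $|J| \ge 2$, the
$f_\alpha$ are orthogonal to $\hat T = \bigotimes_{h \ne i} T_h$.  We have
$$\partial(T'_J) = \sum_{x,\alpha} a_\alpha^{(x)}T_i^{\ot n}
    \ot \bigl(\hat T^{\ot (x-1)} \ot f_\alpha \ot \hat T^{\ot (n-x)}\bigr),$$
and the second factors are linearly independent as $(x,\alpha)$ varies.  So
the support of $\partial(T'_J)$ in $W_i^{\ot n}$ is spanned by the vectors
$a_\alpha^{(x)}T_i^{\ot n}$.  The gate preserves this support.  By
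\eqref{e:equiv}, the $a_\alpha$ span a local space, contrary to
\lem{l:local}.

If $|J| \le 1$, then $T'_J = aT$ for some $i$ and some $a \in A_i$.  By
\eqref{e:equiv}, the tangency condition says that $\sum_x a^{(x)}$ commutes
with every gate.  Let $\mathfrak{a}_i \subseteq A_i$ be the space of all such
$a$.  For $a \in \mathfrak{a}_i$, the operator $(e^a)^{\ot n}$ also commutes
with every gate.  Thus the holomorphic map
$$\mathfrak{a}_1 \times \cdots \times \mathfrak{a}_s \to W, \qquad
    (a_1,\ldots,a_s) \mapsto e^{a_1}T_1 \ot \cdots \ot e^{a_s}T_s,$$
takes values in the zero set of $I_\chi$, and its derivative at $0$ maps
onto the tangent space.  So the dimension of the zero set at $T$ equals the
dimension of the tangent space, which is regularity.
\end{proof}

\begin{proof}[Proof of \lem{l:span}] Let $N$ exceed $\dim W$ and all of the
arities.  The $\Delta_N$-fixed vectors form a unitary representation of the
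abelian group $\Gamma_N/\Delta_N$, so they are spanned by common eigenvectors
of $\Gamma_N$.  These are symmetric tensors, since $\bigwedge^N W = 0$.  The
eigenvalue $\chi(U)$ of a gate lies in the spectrum of $U_W$, so only finitely
many $\chi$ occur, independently of $N$.  Identify the symmetric tensors with
the dual of the degree $N$ polynomials on $W$, so that $T^{\ot N}$ is
evaluation at $T$.  A symmetric tensor $v$ has eigenvalues $\chi$ if and only
if it is killed by all functionals $(\phi \circ (U_W - \chi(U))) \ot \psi$,
with $U \in \cG$, $\phi \in (W^{\ot n})^*$, and $\psi \in (W^{\ot (N-n)})^*$.
The corresponding polynomials span the degree $N$ part $(I_\chi)_N$.  So the
$\chi$-eigenspace is the annihilator $(I_\chi)_N^\perp$.

Choose a minimal homogeneous primary decomposition $I_\chi = \bigcap \mq$.
Then $(I_\chi)_N^\perp = \sum \mq_N^\perp$, and we consider each $\mq$ in
turn.

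Suppose that $\mq$ has a non-degenerate zero.  By \lem{l:smooth}, $I_\chi$
becomes prime after localizing at that point, so $\mq$ is prime.  The
non-degenerate zeros of $\mq$ are Zariski dense among all of its zeros.  By
the Nullstellensatz, $\mq_N^\perp$ is spanned by vectors of type (a).

Otherwise, since the zero set of $\mq$ is irreducible, all of its points are
degenerate in the same slot $j$.  Write $W = V_j \ot W'$ and view its elements
as matrices with $d$ rows.  Then $\mq$ contains some power $\mathfrak{m}^c$,
with $c \ge 1$, of the ideal $\mathfrak{m}$ generated by the $d \times d$
minors.  By Schur--Weyl duality, the symmetric tensors decompose under
$\GL(V_j) \times \GL(W')$ as
$$\bigoplus_\lambda S_\lambda(V_j) \ot S_\lambda(W'),$$
where $\lambda$ runs over partitions of $N$ with at most $d$ parts.  The
$\lambda$-summand is supported in the $\lambda$-isotypic part $S_\lambda(V_j)
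\ot [\lambda]$ of $V_j^{\ot N}$, where $[\lambda]$ is the irreducible
$S_N$-module.  The dual space of polynomials is irreducible or zero.  Its
highest weight vector is a product of minors, $\lambda_d$ of which have size
$d$ \cite[\S5.6]{GW}.  So it lies in $\mathfrak{m}^c$ when $\lambda_d \ge c$.
It follows that every vector in $\mq_N^\perp$ is supported in
$$\bigoplus_{\lambda_d < c} S_\lambda(V_j) \ot [\lambda].$$
The number of these $\lambda$ and the dimensions of the $S_\lambda(V_j)$ are
bounded by polynomials in $N$, while
$$\dim [\lambda] \le \frac{N!}{\lambda_1! \cdots \lambda_d!}
    \le N^c(d-1)^N.$$
So for large $N$, the vectors in $\mq_N^\perp$ are of type (b).

If every stable tensor is non-degenerate, then in the second case $\mq$ has
no zero other than $0$.  Then $\mq_N^\perp = 0$ for large $N$.
\end{proof}

\begin{proof}[Proof of \lem{l:finite}] The structures in conditions 1 through
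4 form finitely many $\U(V)$-orbits, and the antiunitary operators form a
compact set.  Fix an open neighborhood $O$ of $1$ in $\PU(V)$ that contains
no non-trivial subgroup.  If a non-scalar unitary $X$ satisfies condition 5,
then so does a power of $X$ whose class lies outside of $O$.  Thus we may
let all of the structures range over one compact space, in which each gate
preserves a closed subset.  If every finite subset of $\cG$ preserves some
structure, then so does $\cG$.  The same argument applies to conditions 1
through 3 alone.
\end{proof}

\section{Proof of the main results}
\label{s:main}

\begin{proof}[Proof of \thm{th:sectors}] Since $S_N$ normalizes $G_N$, the
closure $\overline{\Delta}_N$ lies in the compact group $G_NS_N$, which has
the same identity component as $G_N$.  Also $\overline{\Delta}_N$ contains
the commutators of $G_N$, so it contains the connected, perfect group $K_N$.
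Therefore $K_N$ is also the commutator subgroup of the identity component of
$\overline{\Delta}_N$.

Take $N$ large enough that \lem{l:span} applies to $W = V^{\ot t} \ot
(V^*)^{\ot t}$ for all $t \le t_0$, and that $(d-\frac12)^N \ge 2t_0$.
Decompose $V^{\ot N}$ into orthogonal, irreducible $\Delta_N$-modules.  The
commutant of $\Delta_N$ consists of symmetric tensors in $(V \ot V^*)^{\ot
N}$, so there are at most $(N+1)^{d^2}$ summands.  Let $M_0$ be the sum of
those of dimension less than $(d-\frac12)^N$.  This gives property 2, and it
shows that $M_0 \ne V^{\ot N}$ for large $N$.

Let $M$ be one of the other summands, and let $K$ be the image of
$\overline{\Delta}_N$ in $\U(M)$.  For $t \le t_0$, the orthogonal projection
$$W^{\ot N} \to M^{\ot t} \ot (M^*)^{\ot t}$$
maps the fixed vectors onto the fixed vectors.  It kills the vectors of type
(b) in \lem{l:span}, because in some slot their support is a $\Delta_N$-module
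of smaller dimension than the irreducible module $M$.  By \lem{l:pair}, it
sends each vector of type (a) to a product of fixed vectors in pairs of slots.

By Schur's lemma, each matching of the slots contributes at most one such
product, up to a scalar.  If $M$ is not self-dual, then exactly the $t!$
matchings of copies of $M$ with copies of $M^*$ contribute.  If $M$ is
self-dual, then all $(2t-1)!!$ matchings contribute.  In either case the
products are linearly independent, since $\dim M \ge 2t$.  So $m_t(K) = t!$
for all $t \le t_0$ in the first case, and $m_t(K) = (2t-1)!!$ for all $t \le
t_0$ in the second.  By \lem{l:indisc}, $K$ is infinite modulo phases.  By
\lem{l:adj}, the commutator subgroup of its identity component is $\SU(M)$,
$\SO(M)$, or $\USp(M)$.  This group is the image of $K_N$.
\end{proof}

\begin{proof}[Proof of \thm{th:univ}] If the gates preserve one of the five
structures, then so does every element of $G_N$, regarded as a gate of arity
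$N$.  For $N \ge 2$, the unitaries that do so form a proper subgroup.  So
$\cG$ is not universal.

Conversely, suppose that none of the conditions holds.  By \lem{l:finite},
we may assume that $\cG$ is finite.  If $S$ is the support of a stable tensor
in one slot, then the gates preserve $S^{\ot n}$.  Since condition 4 fails,
every stable tensor is non-degenerate.

A stable tensor in $V \ot V^*$ or in $V \ot V$ is the same as a non-zero
linear or antilinear map $X:V \to V$ such that $X^{\ot n}$ commutes with each
gate up to a phase.  Then $(XX^\dagger)^{\ot n}$ commutes with each gate.  So
the gates preserve $S^{\ot n}$, where $S$ is now the top eigenspace of
$XX^\dagger$.  Thus $S = V$, and $X$ is a multiple of a unitary or an
antiunitary.  Since condition 5 fails, $X$ is a linear scalar map.

By the last sentence of \lem{l:span}, for large $N$ the $\Delta_N$-module
$V^{\ot N}$ is irreducible and not self-dual.  The proof of \thm{th:sectors}
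then shows that $K_N = \SU(V^{\ot N})$.
\end{proof}

To obtain an encoding, we must control all of the sectors $M_i$ at the same
time.  As in \cite{Kuperberg}, where this is done with Hall's lemma, the
point is that two sectors are independent unless they are isomorphic or dual.

\begin{lemma}[Encoding] Let $\cG$ be finite and primitive.  For large $N$
there is an orthogonal decomposition
$$V^{\ot N} \cong (\C^4 \ot F) \oplus F'$$
with these properties.
\begin{enumerate}
\item For every $u \in \SO(16)$, acting on $\C^4 \ot \C^4$, the group
$K_{2N}$ contains the operator that is $u \ot 1_{F \ot F}$ on $(\C^4 \ot
F)^{\ot 2}$ and is the identity on its orthogonal complement.
\item Some standard basis vector $\xi \in V^{\ot N}$ has the form $\xi = e_1
\ot \mu + \xi'$, with $0 \ne \mu \in F$ and $\xi' \in F'$.
\end{enumerate}
\label{l:encode} \end{lemma}

\begin{proof} Apply \thm{th:sectors} to $N$ and to $2N$.  Exactly one simple
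ideal of $\Lie(K_N)$ acts non-trivially on each $M_i$ with $i \ge 1$.  For a
classical simple Lie algebra of large rank, the non-trivial representations
of least dimension are the defining representation and its dual.  Therefore
the ideal that acts on $M_i$ acts trivially on $M_0$, and it acts
non-trivially on another $M_j$ only if $M_j$ is isomorphic to $M_i$ or
$M_i^*$.  The same holds for $2N$.

Let $M = M_1$, and choose a standard basis vector $\xi$ that is not
orthogonal to $M$.  Collect the components of $\xi$ in the summands
isomorphic to $M$, and the complex conjugates of its components in any other
summands isomorphic to $M^*$.  They span a non-zero subspace $S \subseteq M$
of dimension at most $(N+1)^{d^2}$, which is much less than $\dim M$.  The
ideal that acts on $M$ consists of the skew-Hermitian matrices over $\C$
(with trace zero), $\R$, or the quaternions.  Choose an orthonormal frame
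$e_1,\ldots,e_4$ over the same division algebra, such that $e_1$ is not
orthogonal to $S$, while the span of $e_2,e_3,e_4$ is orthogonal to $S$.
Embed $\mso(4)$ in the ideal as the real matrices in this frame.  As an
$\mso(4)$-module, $V^{\ot N}$ is then a sum of copies of $\C^4$ and of the
trivial module.  This is the desired decomposition, and property 2 holds by
the choice of frame.

For property 1, note that
$$\mso(4) \oplus \mso(4) \subseteq \Lie(K_N) \oplus \Lie(K_N)
    \subseteq \Lie(K_{2N}).$$
Given $Y \in \mso(16)$, define an operator $\tilde Y$ on every unitary
representation of $\mso(4) \oplus \mso(4)$.  It acts as $Y$ on each copy of
the irreducible module $\C^4 \ot \C^4$, and as zero on all other irreducible
summands.  The operator $\tilde Y$ is traceless and skew-Hermitian, and it
commutes with intertwiners.  Since $Y$ is antisymmetric, $\tilde Y$ acts on a
dual representation as minus its transpose.

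Now let $M'_0, M'_1, \ldots$ be the summands of $V^{\ot 2N}$ in
\thm{th:sectors}.  By the properties just listed, the action of $\tilde Y$ on
each $M'_i$ with $i \ge 1$ lies in the classical Lie algebra of $M'_i$.
Moreover, these actions correspond to each other on isomorphic or dual
summands.  So there is an element of $\Lie(K_{2N})$ that agrees with $\tilde
Y$ on all of these summands and is zero on $M'_0$.  The operator $\tilde Y$
is also zero on $M'_0$.  Indeed, $(\C^4 \ot F)^{\ot 2}$ lies in a sum of
irreducible $K_N \times K_N$-modules of dimension $(\dim M)^2 \ge
(d-\frac12)^{2N}$, so it is orthogonal to $M'_0$.  Thus $\tilde Y \in
\Lie(K_{2N})$, and property 1 follows by exponentiating.
\end{proof}

\begin{proof}[Proof of \cor{c:bqp}, part 1] By \lem{l:finite}, we may assume
that $\cG$ is finite.  In \lem{l:encode}, let $L_0 \subseteq \C^4$ be a plane
that is isotropic for the standard symmetric form, and let $L = L_0 \ot \mu$.
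Then $L_0 \ot L_0$ is orthogonal to its complex conjugate.  So each $u \in
\SU(L_0 \ot L_0)$ extends to the element $u \oplus \bar u \oplus 1$ of
$\SO(16)$, and the lemma realizes it on $L \ot L$.
\end{proof}

\begin{proof}[Proof of \thm{th:qubit}] When $d = 2$, the algebra in condition
3 is the diagonal algebra in some orthonormal basis, and the unitaries that
normalize its tensor powers are the monomial ones.  So (b) says exactly that
$\cG$ is not primitive.  If (b) fails, then (a) holds by \cor{c:bqp}.

If (a) holds, then $\msu(4)$ is a subquotient of the compact Lie algebra
$\Lie(G_{2N})$, and hence a subalgebra of it.  If (b) holds, then
$\Lie(G_{2N})$ is abelian or is contained in $\mathfrak{u}(1) \oplus
\msu(2)^{\oplus 2N}$.  Since $\msu(4)$ has no non-zero homomorphism to
$\mathfrak{u}(1)$ or $\msu(2)$, the two cases are exclusive.
\end{proof}

\section{Other results}
\label{s:other}

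\begin{proof}[Proof of \cor{c:bqp}, part 2] The difficulty is that a standard
basis vector need not lie in the code.  Take the data of \lem{l:encode} and
let $p = \|\mu\|^2 > 0$.  Call a group of $N$ qudits a \emph{block}, and call
a block \emph{active} on the summand $\C^4 \ot F$.  Read $\C^4$ as a flag bit
and a data bit, with $e_1 = |00\rangle$.  By the lemma, we can apply any
element of $\SO(16)$ to two blocks in such a way that nothing happens unless
both are active.  We start every block in the state $\xi$.  The initial state
is an orthogonal sum over the patterns of active blocks, weighted as if the
blocks were active independently with probability $p$.  Our operations
preserve each pattern.

It is enough to simulate a circuit on $w$ qubits that starts in $|0 \cdots
0\rangle$, uses a fixed finite set of gates in $\SO(4)$ with algebraic
entries, and has one output bit \cite{RG}.  Give each of its qubits a register
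of $b$ blocks, and proceed in three stages.

First, in each register, for $j = 2,\ldots,b$ in order and for each $i < j$,
flip the flag of block $j$ if the flag of block $i$ is $0$.  This operation
is an even permutation of the 16 basis states.  Afterwards, the first active
block in each register has flag $0$ and all later active blocks have flag $1$.

Second, simulate each two-qubit gate as follows.  For every pair of blocks,
one from each of the two registers, apply the gate to the data bits
conditional on both flags being $0$.  Provided that every register has an
active block, the data bits of the first active blocks undergo the given
circuit.

Third, take $b$ new blocks.  For each block of the output register and each
new block, apply a rotation of $\C^4$ that sends $e_1$ to $e_2$ in the new
block, conditional on flag $0$ and data $1$ in the old one.  If the output bit
is $0$, then the new blocks stay in the state $\xi$.  If it is $1$, then each
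becomes $e_2 \ot \mu + \xi'$, whose inner product with $\xi$ is $1-p$.  Measure
the new blocks in the standard basis, and accept unless all of them read $\xi$.

The acceptance probability differs from that of the given circuit by at most
$w(1-p)^b + (1-p)^{2b}$, so $b = O(\log w)$ suffices.  We have used only a
fixed finite list of elements of $K_{2N}$, and it remains to approximate them
by circuits.  The compact group $K_{2N}$ is defined over the real algebraic
numbers, and the conclusion of \lem{l:encode} is a semialgebraic condition on
the decomposition.  By the Tarski--Seidenberg principle, we may choose the
decomposition, and hence these elements, to have algebraic entries.  The
commutators of those circuits that lie in the identity component of $G_{2N}$
generate a dense subgroup of $K_{2N}$.  Since $K_{2N}$ is semisimple,
finitely many of them already do so.  Finally, the Solovay--Kitaev theorem
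holds in any connected Lie group with a perfect Lie algebra
\cite{Kuperberg2}.  Given a finite, symmetric, densely generating set and a
target, all with algebraic entries, it finds an $\epsilon$-approximating
word in time polynomial in $\log(1/\epsilon)$.  This completes the simulation.
\end{proof}

\begin{proof}[Proof of \cor{c:ham}] Case (a) gives condition 4 of
\thm{th:univ}.  Cases (b), (c), and (d) give condition 5.  In (c) we take
$X$ to be complex conjugation in the given basis.  In (d) we take $X$ to be
the spin flip, which is the antiunitary that negates all three Pauli matrices.

Conversely, suppose that one of the five conditions holds, and differentiate
at $s=0$.  Condition 1 makes each $H$ a sum of one-qubit terms, which is a
case of (d).  Condition 2 makes each $H$ zero.  Condition 3 makes each $H$
diagonal, so it gives (a), as does condition 4.  Since $H$ is traceless,
condition 5 says that $X^{\ot n}$ commutes with $iH$.  This gives (b) if $X$
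is unitary, or if $X$ is antiunitary and $X^2$ is not a scalar.  Otherwise
$X$ is antiunitary, $X^2 = \pm 1$, and $X^{\ot n}$ anticommutes with $H$.  If
$X^2 = 1$, then $X$ is complex conjugation in some orthonormal basis, which
gives (c).  If $X^2 = -1$, then $X$ is the spin flip up to a phase, which
gives (d).
\end{proof}

\begin{remark} We note three limits of these results.  For $d > 2$, a gate
set that is not primitive can still be encoded universal; an example is a
universal set acting on the first factor of $V = \C^2 \ot \C^2$.  We have not
determined which imprimitive sets have this property.  Second, the three
families in \thm{th:qubit} can be simulated classically in their own basis,
but they can be hard to sample from in another basis \cite{BFK}, and we do
not classify that behavior.  Third, our proof gives no explicit bound on the
block size of the encoding.
\end{remark}

\end{document}
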